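\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\Eff}{\mathcal{E}}
\newcommand{\cell}{\mathsf{c}}
\newcommand{\betac}{\beta_{\mathrm c}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\DeclareMathOperator{\artanh}{artanh}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Non-planar Ising models with a free boundary]{Non-planar Ising models with a free boundary:\\ universality of the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

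\begin{abstract}
We consider ferromagnetic Ising models on $\Z^2\times F$, with $F$ finite, whose couplings have finite range and the symmetries of the square lattice. This class contains films of any thickness, with or without defect planes, and two-dimensional models with crossing bonds. We prove that, at the critical temperature, the two-point function along a free boundary lies between $n^{-1-o(1)}$ and $C/n$. The boundary exponent is therefore $\eta_\parallel=1$ throughout the class, as in the exactly solved case. The proof uses no exact solution and no small parameter.
\end{abstract}

\maketitle

\section{Introduction and results}

In 1967, McCoy and Wu~\cite{MW} computed the correlations of the nearest-neighbor Ising model along the free edge of a half-plane, and found that the critical two-point function decays like $1/n$. This exponent also governs defect lines at the critical temperature. It makes a weak coupling between two half-planes marginal, in agreement with the continuously varying exponents discovered by Bariev~\cite{Bariev} and by McCoy and Perk~\cite{MP}. All these computations rest on the free-fermion structure of planar models, which is lost as soon as bonds cross.

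Away from the critical point, exact computations can be replaced by probabilistic arguments. Ott and Velenik~\cite{OV} did this for defect lines in Potts models. They asked what happens at the boundary of the system, and for defects of higher dimension, which can order on their own. The ordering of a two-dimensional Ising defect, surface or film is expected to have the critical exponents of the planar model. For surfaces, this prediction is listed as an open problem in~\cite{GLMX}. We are not aware of a critical exponent having been determined even for the nearest-neighbor model on two layers, with equal couplings.

The purpose of this paper is to determine one. We show that the exponent of McCoy and Wu is shared by all symmetric finite-range ferromagnets in two dimensions, films included.

\subsection{The boundary exponent}

Let $F$ be a finite set with a distinguished element $o$. We identify $\Z^2$ with the layer $\Z^2\times\{o\}$, and measure distances in $\Z^2\times F$ by the sup-norm of the projections on $\Z^2$. Consider spins $\sigma_x=\pm1$ with formal energy $-\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y$, where the couplings $J_{xy}\ge0$ satisfy the following conditions.
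\begin{enumerate}[label=(J\arabic*)]
\item There is an integer $\varrho\ge1$ such that $J_{xy}=0$ at distances larger than $\varrho$.
\item $J$ is invariant under the translations, rotations and reflections of $\Z^2$, acting on the first factor.
\item $J_{xy}>0$ for nearest neighbors in $\Z^2\times\{o\}$, and each fiber $\{z\}\times F$ is connected by its own bonds of positive coupling.
\end{enumerate}
Examples are the square lattice with nearest- and next-nearest-neighbor couplings of any strength, and the film $\Z^2\times\{-k,\dots,k\}$ with arbitrary positive couplings in its middle plane.

Let $\betac\in(0,\infty)$ be the inverse temperature at which spontaneous magnetization appears. For $D\subset\Z^2$, let $G_D(x,y)$ be the two-point function in $D\times F$ with free boundary condition. Write $\Hp=\Z\times\Z_{\ge0}$ and $B_n=[-n,n]\times[0,n]$. We study
\[
G(n)=G_{\Hp}\bigl((0,0),(n,0)\bigr),
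\]
and the magnetization $M(n)$ at the origin of $\Hp\times F$ when all spins outside $B_n\times F$ are set to $+1$.

\begin{theorem}\label{thm:main}
Assume \textup{(J1)--(J3)} and let $\beta=\betac$. There exist $C<\infty$ and, for every $\epsilon>0$, a constant $c_\epsilon>0$ such that, for all $n\ge m\ge1$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{it:up} $G(n)\le C/n$;
\item\label{it:low} $G(n)\ge c_\epsilon\,(m/n)^{1+\epsilon}\,G(m)$;
\item\label{it:hyp} $C^{-1}G(n)\le M(n)^2\le C\,G(n)$.
\end{enumerate}
In particular, $G(n)=n^{-1+o(1)}$ and $M(n)=n^{-1/2+o(1)}$.
\end{theorem}

The response to a boundary field follows. Let $\mathsf m(h)$ be the magnetization at the origin of $\Hp\times F$, at $\betac$, when the Boltzmann weight is multiplied by $\exp(h\sum_{k\in\Z}\sigma_{(k,0)})$.

\begin{corollary}
For $0<h\le\frac12$, we have $\tanh h\le\mathsf m(h)\le Ch\log(1/h)$.
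\end{corollary}

Indeed, the lower bound is Griffiths' inequality. The GHS inequality~\cite{GHS} gives $\mathsf m(h)\le M(n)+h\sum_{|k|\le n}G(k)$, and one takes $n=\lceil h^{-2}\rceil$. The upper bound has the order found in~\cite{MW}.

\subsection{Relation to earlier work}

Universality is known for \emph{small} finite-range perturbations of the planar model. See~\cite{GGM} for energy correlations, \cite{CGG} for the scaling limit of boundary spin correlations, and the recent preprint~\cite{OAI} for bulk spin correlations. Where they apply, these results are more precise than ours.

The closest nonperturbative work is that of Aizenman, Duminil-Copin, Tassion and Warzel~\cite{ADTW}. For finite-range models on $\Z^2$, they proved that critical boundary correlations are asymptotically the Pfaffians of the two-point function. Their theorem leaves the two-point function itself undetermined. We use their key idea, that loops of a sourceless current join two paths which cross without touching. We need it in rough domains and in a stronger form, so we give a complete proof.

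Two other ideas have a history. The prediction that the energy density at a boundary has scaling dimension $2$, because it moves the boundary, is classical in physics~\cite{BC}. It is related to the counting arguments for half-plane exponents in percolation~\cite{LSW}. The telescoping in Section~\ref{sec:UB} is modeled on the surface tension bound of Lebowitz and Pfister~\cite{LP}.

\subsection{Open problems}

Several natural questions are not answered here.
\begin{itemize}
\item Prove that $nG(n)$ has a positive limit. Our lower bound loses a factor $n^{o(1)}$.
\item Obtain the bulk exponents $\nu=1$ and $\eta=1/4$ for the same class of models.
\item Treat a defect plane in a disordered bulk of \emph{infinite} thickness. Our constants depend on $F$.
\end{itemize}

\section{Graphical representations, notations and strategy of the proof}

\subsection{Graphical representations}

We identify $D\subset\Z^2$ with the graph on $D\times F$ whose edges are the pairs with $J_{xy}>0$. To \emph{wire} a set $S\subset D$ means to identify all vertices of $S\times F$. Sets that appear as arguments, as in $G_D(X,Y)$, are wired separately. Further wired sets are written as superscripts. By Griffiths' inequalities, correlations increase when the domain grows or a set is wired. We use this without comment.

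Let $D$ be finite, possibly with wired sets, and put $\tau_e=\tanh(\beta J_e)$. For a set of edges $\eta$, let $\partial\eta$ be the set of vertices of odd degree after wiring. Its elements are called \emph{sources}. The high-temperature expansion defines the measure
\[
\W_D^A(\eta)=Z_D^{-1}\,\mathbf 1_{\{\partial\eta=A\}}\prod_{e\in\eta}\tau_e ,
\qquad Z_D=\sum_{\partial\eta=\varnothing}\prod_{e\in\eta}\tau_e .
\]
Its total mass is $\langle\sigma_A\rangle_D$, where $\sigma_A=\prod_{a\in A}\sigma_a$. Paths, components and the symbol $\lra$ always refer to the graph \emph{before} wiring. We write $\K_a$ for the component of $a$ in $\eta$. We need four standard facts.

\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item\label{R:FK} \textbf{Random-cluster coupling}~\cite{GJ,ADTW}. Sample a configuration from the random-cluster measure $\phi_D$ with $q=2$ and the same wired sets. On the event $\mathcal F_A$ that it has a subset with sources $A$, choose one uniformly. This produces $\W_D^A$. Thus $\W_D^A(E)\le\phi_D(E\cap\mathcal F_A)$ for increasing $E$.

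\item\label{R:Markov} \textbf{Markov property and monotonicity}~\cite{Grimmett}. Suppose that $D$ sits in a larger graph, and that only vertices of two disjoint sets $X,Y\subset D$ are wired or touch outside edges. Given the outside edges, the random-cluster probability that $X\lra Y$ in $D$ is at most $2g/(1+g)$, where $g=G_D(X,Y)$.

Suppose next that the graph is a half-plane near a boundary point $w$, and that the copy of $B_n$ based at $w$ has no wired vertex. Given the edges not touching this half-box, the probability of an \emph{arm} from $w$ to its complement is at most $M(n)$.

Both bounds persist if edges are deleted. They multiply over regions at mutual distance larger than $\varrho$.

\item\label{R:comp} \textbf{Weights of components.} For a connected graph $\K$ with sources $a,b$, the weight $\W_D^{ab}(\K_a=\K)$ is nonincreasing in $D\supset\K$. Indeed, if $E$ is the set of edges of $D$ touching $\K$, this weight is $\prod_{e\in\K}\tau_e\big/\langle\prod_{e\in E}(1+\tau_e\sigma_e)\rangle_{D\setminus E}$.

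\item\label{R:switch} \textbf{Switching}~\cite{GHS,Aiz,ADS}, in the form of~\cite{Lis}. Let $\W^{A,A'}$ be the product measure of $\eta_1$ with sources $A$, of $\eta_2$ with sources $A'$, and of a Bernoulli percolation $\zeta$ on $D$ with parameters $\tau_e^2$. The wired sets of $\eta_1$ and $\eta_2$ may differ. Put $\omega=\eta_1\cup\eta_2\cup\zeta$. Under $\W^{A,A'}$, connections refer to $\omega$. The weight of $(\eta_1,\eta_2,\omega)$ is proportional to
\[
\prod_{e\in\eta_1\triangle\eta_2}\tau_e\prod_{e\in\omega\setminus(\eta_1\triangle\eta_2)}\tau_e^2\prod_{e\notin\omega}(1-\tau_e^2).
\]
Hence, for any rule selecting $P(\omega)\subset\omega$, the map $(\eta_1,\eta_2,\omega)\mapsto(\eta_1\triangle P,\eta_2\triangle P,\omega)$ is injective and preserves weights. We call this \emph{switching along $P$}.
\end{enumerate}

In a strip $\St_L=\Z\times[0,L]$, clusters have exponential tails, so these facts pass to the infinite-volume limit.

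Let $A=\{x,y,u,v\}$, with nothing wired. For $a\in\{y,u,v\}$, let $N_a$ be the $\W^{A,\varnothing}$-weight of the event that $a$ is the only other point of $A$ connected to $x$. Switching gives
\begin{equation}\label{eq:four}
\begin{aligned}
\langle\sigma_A\rangle_D-G_D(x,y)G_D(u,v)&=N_u+N_v,\\
\Delta(u,v):=G_D(x,u)G_D(y,v)-G_D(x,v)G_D(y,u)&=N_u-N_v .
\end{aligned}
\end{equation}
In particular, the covariance in the first line is at least $|\Delta(u,v)|$. Switching also shows that $\langle\sigma_A\rangle_D$ is at most the sum, over the three pairings, of the products of two-point functions. Both inequalities are due to Lebowitz.

\subsection{Notations}

Throughout, $\beta\in[\betac/2,\betac]$. The constants $c,C$ depend only on $J$ unless stated otherwise, and $\asymp$ denotes equality up to such constants. We omit integer parts and write $\Lambda_n=[-n,n]^2$.

A \emph{polygon} is the set of lattice points in a closed Jordan domain bounded by lattice segments, whose nonadjacent sides are at distance larger than $10\varrho$. A \emph{layer} is a set of points of $D$ within distance $\varrho$ of a specified arc of $\partial D$.

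To each edge of $D$ we assign an L-shaped nearest-neighbor path in $D$ joining the projections of its endpoints. This defines the \emph{shadow} of a set of edges. The \emph{window} at $z\in D$ is $D\cap(z+\Lambda_{3\varrho})$, which is a connected graph by (J3). Two subgraphs \emph{meet at $z$} if both have a vertex in this window.

Two paths that join interlaced boundary points or layers of a polygon must meet, since their shadows, extended to $\partial D$, intersect. With probability at least $p_0=p_0(J)>0$, the configuration $\zeta$ contains all edges of a given window. Therefore, \emph{given $\eta_1$ and $\eta_2$, two of their components that meet are connected in $\omega$ with probability at least $p_0$}. Switching along a path from $b$ to $c$, we obtain
\begin{equation}\label{eq:meet}
\W_D^{ab,cd}\bigl(\K_a(\eta_1)\text{ meets }\K_c(\eta_2)\bigr)\le C\,G_D(a,c)\,G_D(b,d).
\end{equation}

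Finally, we set $\alpha(L)=G_{\Z^2}(\Lambda_L,\Z^2\setminus\Lambda_{3L})$, and $\artanh s=\infty$ for $s\ge1$.

\subsection{Outline of the paper}

Suppose that $G(n)\approx n^{-\eta_\parallel}$. By~\eqref{eq:four}, a bump of size $\ell$ on the boundary should change a correlation at distance $L$ by a determinant of two-point functions, of relative size $(\ell/L)^{\eta_\parallel+1}$. It takes $(L/\ell)^2$ bumps to move the boundary by $L$, and doing so changes the correlation by a constant factor. Hence $\eta_\parallel+1=2$.

Section~\ref{sec:basic} compares two-point functions in different geometries. In Section~\ref{sec:UB}, we run the argument above with microscopic bumps, which gives the upper bound. The lower bound requires macroscopic bumps. Section~\ref{sec:crit} shows that $G$ is doubling and constructs loops. Section~\ref{sec:planar} uses these loops to bound the effect of one bump by a determinant. We cannot estimate a single determinant along a rough boundary, but their \emph{sum} is bounded by an area. In Section~\ref{sec:LB}, we therefore move the boundary by always adding the bump of least effect.

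\section{Basic properties and estimates}\label{sec:basic}

\subsection{Crossing inequalities}

\begin{lemma}\label{lem:cross}
Let $D$ be a polygon, a strip or $\Hp$. All points below lie on $\partial D$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $a,b,c,d$ are in cyclic order, then
\[
G_D(a,c)G_D(b,d)\le C\,G_D(a,b)G_D(c,d).
\]
\item Let $S$ be a layer, and $X$ a layer or a point. If $w,w'$ separate them on $\partial D$, then
\[
G_D(X,S)G_D(w,w')\le C\,G_D(X,w)\,G_D^X(w',S).
\]
\item If $w,w'$ separate a layer $S$ from both $u$ and $v$, then
\[
G_D^S(u,v)G_D(w,w')\le C\langle\sigma_u\sigma_v\sigma_w\sigma_{w'}\rangle_D .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $D$ is finite. Item (a) follows from~\eqref{eq:meet}.

For (b), let $\eta_1$ have sources $X,S$, both wired. Let $\eta_2$ have sources $w,w'$, with only $X$ wired. The component of $w'$ in $\eta_2$ either touches $X$ or contains a path to $w$. In the second case, it meets a path of $\eta_1$ from $X$ to $S$. So $w'\lra X$ with conditional probability at least $p_0$, and we switch along such a connection.

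For (c), let $\eta_1$ have sources $u,v$ with $S$ wired, and let $\eta_2$ have sources $w,w'$. Either $\eta_1$ joins $u$ to $v$, or it joins both to $S$ by paths that meet the path of $\eta_2$. So $u\lra v$ with conditional probability at least $p_0^2$, and we switch.
\end{proof}

Applying (a) to the points of abscissas $0,m,n,n+m$ in $\Hp$ gives
\begin{equation}\label{eq:mono}
G(n)\le C_0\,G(m)\qquad(m\le n).
\end{equation}

\subsection{Confinement}

The next lemma shows that traveling far from the boundary is no cheaper than traveling along it.

\begin{lemma}\label{lem:conf}
There is $C_1$ such that, for $s\ge\varrho$ and $L\ge100s$,
\begin{align}
G_{B_{100s}}(0,(t,0))&\ge G(t)-C_1G(s)&&(1\le t\le s),\label{eq:conf}\\
G_{\St_L}(0,(t,L))&\le C_1G(s)&&(t\in\Z).\label{eq:across}
\end{align}
\end{lemma}

\begin{proof}
Let $b=(t,0)$ in the first case and $b=(t,L)$ in the second. Put $\W=\W_{\St_L}^{0b}$ and $T=[-10s,10s]\times[0,L]$. We show that the events
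\[
\{\K_0\not\subset T\}\qquad\text{and}\qquad\{\K_0\subset T,\ \K_0\text{ reaches height }80s\}
\]
have weight at most $CG(s)$. This gives~\eqref{eq:across}. Using~\ref{R:comp} and letting $L\to\infty$, it also gives~\eqref{eq:conf}.

\emph{Leaving $T$.} By symmetry, it suffices to consider the event $E$ that $\K_0$ has a vertex of abscissa larger than $10s$, with $t$ of either sign. Choose $k\in\{8s,10s\}$ with $|k-2t|\ge s$. For $\eta\in E$, let $h(\eta)$ be the least $h$ such that the shadow of $\K_0$ joins $0$ to a point $q$ of abscissa $k$ within $\Z\times[0,h]$. The pairs $(\eta,\eta')\in E^2$ with $h(\eta)\le h(\eta')$ have weight at least $\W(E)^2/2$.

For such a pair, the shadow of $\K_0(\eta')$ contains a vertical crossing of $\Z\times[0,h(\eta)]$ starting at $0$. Move $\eta'$ either by the translation $x_1\mapsto x_1+k$ or by the reflection $x_1\mapsto k-x_1$. The two images of the crossing start at $(k,0)$, and are mirror images of each other in the vertical line through $q$. So $q$ lies on or to the right of one of them, while $0$ lies on or to the left of both. One of the two images therefore meets $\K_0(\eta)$. By~\eqref{eq:meet} and~\eqref{eq:mono},
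\[
\W(E)^2\le CG(k)\bigl(G(k)+G(|k-2t|)\bigr)\le CG(s)^2 .
\]

\emph{Climbing in $T$.} Let $\square=[0,L]^2$. Take points $a,a'$ on adjacent sides of $\square$, at distances $d\ne d'$ from their common corner. This pair is interlaced with its mirror image in the diagonal, so Lemma~\ref{lem:cross}(a) yields
\begin{equation}\label{eq:corner}
G_\square(a,a')\le C\,G(|d-d'|).
\end{equation}
Let $\lambda$ be the weight of the second event. Place one copy of this event in $\square$ with $0$ moved to $(20s,0)$. Place a second copy, reflected in the diagonal, with $0$ moved to $(0,50s)$. By~\ref{R:comp}, each has weight at least $\lambda$ in $\square$. The two components always meet. By~\eqref{eq:meet} and~\eqref{eq:corner}, $\lambda^2\le CG(30s)^2\le CG(s)^2$.
\end{proof}

Now apply Lemma~\ref{lem:cross}(c) in $B_{100s}$. Take $w,u,v,w'$ of abscissas $0,t,2t,3t$, and let $S$ be the full layer along the three other sides. We have $G^S(u,v)\ge G(u,S)G(v,S)\ge M(200s)^2$, and the four-point function is at most $CG(t)^2$. Hence
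\begin{equation}\label{eq:hyp}
M(200s)^2\bigl(G(3t)-C_1G(s)\bigr)\le C\,G(t)^2\qquad(3t\le s,\ s\ge\varrho).
\end{equation}

\subsection{Good scales}

Let $\theta=(2C_0C_1)^{-1}$, $K\ge1$ and $Q\ge3$. An integer $r\ge\varrho$ is \emph{$(K,Q)$-good} if
\[
G(r)\le K\,G(3r)\qquad\text{and}\qquad G(Qr)\le\theta\,G(3r).
\]
We then write $R=200Qr$ and $\mu=G(r)^{1/2}$.

\begin{lemma}\label{lem:good}
Let $r$ be $(K,Q)$-good and $k\ge1$. The following bounds hold, with constants that may depend on $K,Q,k$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $M(R)\le C\mu$.
\item For $1\le t\le kR$, the two-point function $g(t)$ between $0$ and $(t,0)$ in the rectangle $[-R/2,t+R/2]\times[0,R/2]$ is at least $c\mu^2$.
\item For $2R\le h\le kR$, we have $G_{[-6R,6R]\times[0,h]}(0,(0,h))\ge c\mu^2$.
\item Let $a,b\in\Z^2$ and $h\in\Z$ satisfy $13R\le b_1-a_1\le kR$ and $h-a_2,\,h-b_2\in[2R,kR]$. Let $U$ be the arch formed by $[a_1-6R,a_1+6R]\times[a_2,h]$, by $[b_1-6R,b_1+6R]\times[b_2,h]$ and by $[a_1,b_1]\times[h-R,h]$. Then $G_U(a,b)\ge c\mu^2$.
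\item For $L\ge R$, we have $\artanh\alpha(L)\le C(L/R)^2\artanh\bigl(CG(L/100)/\mu^2\bigr)$.
\end{enumerate}
\end{lemma}

Item (a) and Lemma~\ref{lem:cross}(b) have a consequence that we use repeatedly. Suppose that $G_D(w,w')\ge c\mu^2$, and that $D$ is a half-plane around a copy of $B_R$ based at $w'$ and disjoint from $X\cup S$. Then
\begin{equation}\label{eq:replace}
G_D(X,S)\le C\mu^{-1}G_D(X,w).
\end{equation}

\begin{proof}
Item (a) is~\eqref{eq:hyp} with $s=Qr$ and $t=r$.

(b) For $t\le3r$, \eqref{eq:conf} and~\eqref{eq:mono} give $g(t)\ge G(t)/2\ge c\mu^2$. For $t\ge2r$, Lemma~\ref{lem:cross}(a) at the abscissas $0,t-r,t,t+r$ gives $g(t)g(2r)\le Cg(t+r)G(r)$. Thus $g(t+r)\ge cg(t)$.

(c) Take $t=h+4R$ in (b). A random-cluster connection from $0$ to $(t,0)$ has an arm of length $R$ at each end. It also joins the layers $I,I'$ along the two vertical sides of $\mathcal R=[2R,2R+h]\times[0,R/2]$. By~\ref{R:Markov},
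\[
c\mu^2\le2M(R)^2G_{\mathcal R}(I,I'),
\]
so $G_{\mathcal R}(I,I')\ge c$. Turn $\mathcal R$ into $[0,R/2]\times[0,h]$ and enlarge the domain to $[-4R,4R]\times[0,h]$. Apply~\eqref{eq:replace} once on the bottom side and once on the top side, with $w,w'$ at abscissas $\mp2R$. Its hypothesis holds by (b). We obtain the lower bound $c\mu^2$ between $(-2R,0)$ and $(-2R,h)$, and (c) follows by translation.

(d) On the top side of $U$, let $a'',a',b',b''$ have abscissas $a_1-R,\,a_1,\,b_1,\,b_1+R$. Lemma~\ref{lem:cross}(a) gives
\begin{align*}
G_U(a,a')G_U(a'',b'')&\le C\,G_U(a,b'')\,G(R),\\
G_U(a,b'')G_U(b',b)&\le C\,G_U(a,b)\,G(R).
\end{align*}
Conclude with (b), (c) and $G(R)\le C_0\mu^2$.

(e) Let $I,I'$ be as in Lemma~\ref{lem:sub}. Two applications of~\eqref{eq:replace}, followed by~\eqref{eq:across}, bound their correlation by $CG(L/100)/\mu^2$. Insert this in that lemma.
\end{proof}

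\section{Upper bound on $G$}\label{sec:UB}

We now prove Item~\ref{it:up} of Theorem~\ref{thm:main}. Since $G(n)$ is left-continuous in $\beta$, it is enough to bound
\[
T=\sup_{n\ge1}nG(n)
\]
uniformly in $\beta\in[\betac/2,\betac)$. For such $\beta$ the two-point function decays exponentially~\cite{ABF,DT}. (The proof in~\cite{DT} is written for transitive graphs, and applies equally when there are finitely many orbits.) The supremum is therefore attained at some $n_0$, which we may assume to be large.

By maximality and~\eqref{eq:mono}, $r=\lfloor n_0/3\rfloor$ is $(K,Q)$-good with $K,Q$ depending only on $J$. Moreover, $\mu^2\asymp T/R$. For $2R\le w\le4R$, put
\[
f_w(t)=G_{\St_w}(0,(t,0)),\qquad h_w(t)=G_{\St_w}(0,(t,w)).
\]
Lemma~\ref{lem:good} gives $f_w(4R)\ge c\mu^2$ and $h_w(0)\ge c\mu^2$. Also, $f_w(t)\le C\mu^2$ for $t\ge R$. For $t\ge4R$ and $0<s\le t-R$, Lemma~\ref{lem:cross}(a) gives
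\begin{gather*}
f_w(t)h_w(0)\le Cf_w(t-s)h_w(s),\qquad h_w(t-R)h_w(2R)\le Cf_w(t)f_w(R),\\
f_w(t)^2\le Cf_w(2t-R)f_w(R).
\end{gather*}
The first inequality, with $t=4R$, shows that $h_w(R),h_w(2R)\ge c\mu^2$. Altogether,
\begin{equation}\label{eq:strip}
h_w(s)\ge cf_w(t),\qquad h_w(t-R)\le Cf_w(t),\qquad f_w(2t-R)\ge c\,f_w(t)^2/\mu^2 .
\end{equation}
Fix a small constant $\theta_2>0$. Then fix $\theta_1>0$ so small that $f_{2R}(4R)\ge\theta_1\mu^2$, and that $f_w(t)\ge\theta_2\mu^2$ implies $f_w(2t-R)\ge\theta_1\mu^2$.

\begin{lemma}\label{lem:flux}
Let $2R\le w<4R$ and $t\ge4R$. If $f_w(t)\ge\theta_1\mu^2$ and $f_{w+1}(t)\le\theta_2\mu^2$, then $f_{w+1}(t)-f_w(t)\ge c\mu^4$.
\end{lemma}

\begin{proof}
Among the edges of $\St_{w+1}$ that are not in $\St_w$, keep only the nearest-neighbor edges of the layer $o$. Split each vertex of the new row in two. Each half keeps one horizontal edge and half of the vertical coupling. These operations decrease correlations. Summing out the new spins adds a coupling $\lambda_0\ge c$ between each pair of consecutive points $u_s=(s,w)$.

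For $0\le\lambda\le\lambda_0$, let $G^\lambda$ be the two-point function in $\St_w$ with $\lambda$ added on the edges $\{u_s,u_{s+1}\}$, $R\le s<t-R$. Let $x=0$ and $y=(t,0)$. Then $G^{\lambda_0}(x,y)\le f_{w+1}(t)$, and
\[
h_w(s)\le G^\lambda(x,u_s)=G^\lambda(y,u_{t-s})\le Ch_{w+1}(s).
\]
By~\eqref{eq:strip}, $G^\lambda(x,u_s)\ge c\theta_1\mu^2$ for $R\le s\le t-R$. If $\theta_2$ is small enough, \eqref{eq:strip} also shows that the ratio $q(s)=G^\lambda(y,u_s)/G^\lambda(x,u_s)$ satisfies $q(R)\le\frac12$ and $q(t-R)\ge2$. By~\eqref{eq:four},
\[
\frac{d}{d\lambda}G^\lambda(x,y)\ge\sum_{s=R}^{t-R-1}G^\lambda(x,u_s)G^\lambda(x,u_{s+1})\,|q(s+1)-q(s)|\ge c\mu^4 .
\]
Integrate over $\lambda$.
\end{proof}

Let $m=\lceil C\mu^{-2}\rceil$ with $C$ large, so that $m\asymp R/T$. Suppose that $f_w(t)\ge\theta_1\mu^2$ and $w+m\le4R$. Lemma~\ref{lem:flux} then forces $f_{w+m}(t)>\theta_2\mu^2$, and hence $f_{w+m}(2t-R)\ge\theta_1\mu^2$.

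Starting from $w=2R$ and $t=4R$, we can repeat this step $k=\lfloor2R/m\rfloor\ge cT-1$ times. We reach $t\ge2^kR$ with $G(t)\ge\theta_1\mu^2$. Therefore
\[
T\ge tG(t)\ge c\,2^kT .
\]
This bounds $k$, and thus $T$. \qed

\section{Estimates at the critical point}\label{sec:crit}

From now on, $\beta=\betac$.

\subsection{Doubling}

\begin{proposition}\label{prop:doub}
For $1\le m\le n$, we have $G(n)\ge c\,(m/n)^3G(m)$. Moreover, $M(n)^2\asymp G(n)$.
\end{proposition}

\begin{proof}
Moving a point by a bounded distance changes a two-point function by a bounded factor. So Lemma~\ref{lem:crit}, the single-vertex case of Lemma~\ref{lem:sub} and~\eqref{eq:across} give $G(n)\ge cn^{-2}$. In particular, $\Phi(n)=n^3G(n)$ tends to infinity.

Call $n$ a \emph{record} if $\Phi(n)=\max_{m\le n}\Phi(m)$. Let $n$ be a large record and $r=\lfloor n/3\rfloor$. Then $G(r)\le KG(3r)$ with $K=64C_0$. Fix a large constant $Q$. If $G(Qr)>\theta G(3r)$, then $\Phi(Qr)>\Phi(n)$. Otherwise $r$ is $(K,Q)$-good, and Lemmas~\ref{lem:good}(e) and~\ref{lem:crit} give
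\[
G(L)\ge c\,(r/L)^2G(r)\qquad(L\ge R).
\]
In this case $\Phi(Q'n)>\Phi(n)$ for a large constant $Q'$. Thus consecutive records have bounded ratio. The first claim follows from~\eqref{eq:mono}, applied between $n$ and the next record.

By~\ref{R:Markov}, $G(3n)\le M(n)^2$ for $n>\varrho$. For the converse, we show that $M(200s)^2\le CG(s)$. This is trivial if $s$ is bounded or $G(3)<2C_1G(s)$. Otherwise, take the largest $t$ with $3t\le s$ and $G(3t)\ge2C_1G(s)$. By the first claim, $G(t)\asymp G(3t)\asymp G(s)$, and~\eqref{eq:hyp} concludes.
\end{proof}

This proves Item~\ref{it:hyp} of Theorem~\ref{thm:main}. Together with Item~\ref{it:up}, it gives $M(n)\le Cn^{-1/2}$.

\subsection{Regular scales}

Call $r$ \emph{regular} if
\begin{equation}\label{eq:reg}
G(s)\le(r/s)^{1/2}G(r)\qquad\text{for all }r\le s\le Q_0r .
\end{equation}
We shall use~\eqref{eq:reg} at finitely many values of $s/r$, which depend only on $J$. The constant $Q_0$ is chosen larger than all of them, and no other constant depends on it. Since $\sqrt n\,G(n)\to0$, there are infinitely many regular scales.

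By Proposition~\ref{prop:doub}, large regular scales are $(K,Q)$-good for fixed $K,Q$. We can also fix an even integer $Q_1\ge20$ such that, for $L=Q_1R$, the argument of the last $\artanh$ in Lemma~\ref{lem:good}(e) is at most $\frac12$. We call $\ell=Q_1R$ the \emph{unit} associated with $r$. It satisfies
\begin{equation}\label{eq:unit}
\mu^2\asymp G(\ell)\asymp M(\ell)^2,\qquad\alpha(\ell)\le1-c .
\end{equation}
There are infinitely many units. So~\ref{R:Markov} shows that, for each $m$,
\begin{equation}\label{eq:bulkarm}
\phi(\Lambda_m\lra\Z^2\setminus\Lambda_n)\longrightarrow0\qquad(n\to\infty),
\end{equation}
uniformly over subgraphs and over boundary conditions outside $\Lambda_n$.

\subsection{Loops}

The \emph{class} of a set of edges is the parity of the number of crossings between their shadows and the upward ray from $(\frac12,\frac12)$. A cycle of class $1$ is called \emph{odd}.

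\begin{lemma}\label{lem:loop}
Let $\ell$ be a unit and $\mathcal A=\Lambda_{3\ell}\setminus\Lambda_{\ell-1}$. Then
\[
\phi_{\mathcal A}(\text{there is an odd cycle})\ge c.
\]
\end{lemma}

\begin{proof}
On the bottom side of $\Lambda_{3\ell}$, let $a',a,b,b'$ have abscissas $-\frac52\ell,-2\ell,2\ell,\frac52\ell$. An arch joins $a$ to $b$ above the hole, and a thin rectangle joins $a'$ to $b'$ below it. If a random-cluster configuration contains a path of given class between two points, then at least half of its subsets with these sources have that class. By~\ref{R:FK} and Lemma~\ref{lem:good}(b),(d),
\[
\W_{\mathcal A}^{ab,a'b'}(\eta_1\text{ has class }1,\ \eta_2\text{ has class }0)\ge c\mu^4 .
\]
On this event, suppose that neither configuration contains an odd cycle. Then $\eta_1$ contains a path of class $1$ from $a$ to $b$, and $\eta_2$ a path of class $0$ from $a'$ to $b'$. Lift them to the double cover of $\Lambda_{3\ell}$ branched at $(\frac12,\frac12)$, which is a disc. The endpoints of a lift of the second path are interlaced with those of \emph{both} lifts of the first. Opening two windows therefore joins the two lifts of $a$, which creates an odd cycle.

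In all cases, $\omega$ contains an odd cycle with conditional probability at least $p_0^2$. Switch along a path from $a'$ to $b'$. Switching further along an odd cycle changes the class of $\eta_2$, so
\[
c\mu^4\le2\,\langle\sigma_a\sigma_b\sigma_{a'}\sigma_{b'}\rangle_{\mathcal A}\;\W_{\mathcal A}^\varnothing(\eta\text{ has class }1).
\]
The four-point function is at most $M(R)^4\le C\mu^4$, and~\ref{R:FK} concludes.
\end{proof}

\begin{lemma}\label{lem:glue}
For every $\delta>0$ there is $\rho$ with the following property. Let $D\supset z+\Lambda_\rho$ be finite. Fix two paths from the window at $z$ to the complement of $z+\Lambda_\rho$. If $\eta_2$ has law $\W_D^\varnothing$, then $\eta_2\cup\zeta$ connects the two paths with probability at least $1-\delta$.
\end{lemma}

\begin{proof}
Take $z=0$ and fix a large $n$. By~\eqref{eq:bulkarm}, we can choose units $\ell_0<\dots<\ell_{2n+1}=\rho$ so sparse that, with $\phi_D$-probability at least $1-\delta/2$, no $\Lambda_{3\ell_j}$ is connected to the complement of $\Lambda_{\ell_{j+1}/2}$.

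By Lemma~\ref{lem:loop} and monotonicity, the annuli of units $\ell_2,\ell_4,\dots,\ell_{2n}$ each contain an odd cycle with conditional probability at least $c$, given the other annuli. On the previous event, these cycles belong to distinct, well-separated clusters inside $\Lambda_\rho\setminus\Lambda_{3\ell_0}$. By~\ref{R:FK}, each such cluster contains an odd cycle of $\eta_2$ with probability at least $\frac12$, independently of the others.

Each of these cycles meets both paths. It is joined to both by $\zeta$ with probability at least $p_0^2$, again independently. It remains to take $n$ large.
\end{proof}

\section{The effect of a bump}\label{sec:planar}

Let $\ell$ be a unit. A \emph{cell} is a closed square of the grid $\ell\Z^2$. A \emph{terrace} is a polygon made of consecutive nonempty columns of cells, each hanging from the line $\{x_2=0\}$. Its \emph{marked points} are the midpoints of the sides of cells that lie on its boundary. The \emph{foot} of a column is the midpoint of its bottom side.

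The notation $o(\cdot)$ refers to $\ell\to\infty$ along units. It is uniform over terraces with at most $N$ cells, for any fixed $N$. The constants $c,C$ do not depend on $N$.

\subsection{Asymptotic planarity}

Let $D$ be a terrace and $S\subset D$ a possibly empty set. Let $A$ consist of two or four marked points at distance at least $10\ell$ from $S$, and let $x\in A$. We wire $S$ in $\eta_1$, and nothing in $\eta_2$. Let $\Bad_x$ be the event that $\eta_1$ has a component $\K$ such that
\begin{itemize}
\item $\K$ has diameter at least $10\ell$;
\item $\K$ meets $\K_x(\eta_1)$ at a point at distance at least $10\ell$ from $S$;
\item $\K$ is not connected to $x$ in $\omega$.
\end{itemize}

\begin{proposition}\label{prop:planar}
$\W^{A,\varnothing}(\Bad_x)=o(\mu^{|A|})$.
\end{proposition}

\begin{proof}
The total mass is at most $C\mu^{|A|}$, by~\ref{R:Markov} and~\eqref{eq:unit}. Call a component $\K\ne\K_x$ of $\eta_1$ a \emph{candidate} if it has the first two properties. For each candidate, choose a corresponding meeting point as a function of $\eta_1$.

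\emph{Step 1: the number of candidates is tight.} Each candidate crosses an annulus $z+(\Lambda_{3\ell}\setminus\Lambda_\ell)$, with $z\in\ell\Z^2$, that is far from $S$. There are at most $CN$ such annuli, and we fix one.

Reveal the components of the points of $A$. Then reveal, one at a time, the other components touching $z+\Lambda_\ell$. At each stage, the rest of $\eta_1$ has the sourceless law on a subgraph with $S$ wired. By~\ref{R:FK}, \ref{R:Markov} and~\eqref{eq:unit}, it crosses the annulus with probability at most $1-c$. So the number of crossing components has a geometric tail under the normalized measure.

\emph{Step 2: meeting points in the bulk.} Let $\delta>0$ and let $\rho$ be given by Lemma~\ref{lem:glue}. The pair $(\eta_2,\zeta)$ is independent of $\eta_1$. Hence a candidate whose meeting point is at distance larger than $\rho$ from $\partial D$ fails to be connected to $x$ with conditional probability at most $\delta$.

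\emph{Step 3: meeting points near the boundary.} Fix $\rho$. In this step, constants may depend on $\rho$ and $N$. Let $z$ be within distance $\rho$ of $\partial D$ and at distance at least $10\ell$ from $S$. Let $z_1,z_2$ be vertices in its window. We bound the weight of the event that $z_1\in\K_x$ and that $\K_{z_2}$ is a candidate.

Condition on $\K_{z_2}$, and let $A'\subset(A\setminus\{x\})\cup\{S\}$ be its set of sources. The rest of $\eta_1$ has sources $A\triangle A'$ and joins $x$ to $z_1$. Add an independent sourceless configuration on the same graph, and switch along this connection. Then use Griffiths' inequality and sum over $\K_{z_2}$. We obtain the bound
\begin{equation}\label{eq:three}
\sum_{A'}\phi_D^S\bigl(\mathcal F_{A'},\ z_2\text{ has an arm of length }\ell/20\bigr)\,
\langle\sigma_x\sigma_{z_1}\rangle_D^S\,
\langle\sigma_{A\triangle A'\triangle\{x,z_1\}}\rangle_D^S .
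\end{equation}
Each of the three factors involves one vertex of the window. Each point of $A$ occurs in exactly one factor.

Let $\pi(z)$ be the largest conditional probability that the window has an arm of length $\ell/20$ in $D$. Let $d(z)$ be the distance from $z$ to $\ell\Z^2$. By finite energy, \ref{R:Markov} and Proposition~\ref{prop:doub},
\[
\pi(z)\le CM(1+d(z))\le C(1+d(z))^{-1/2}.
\]
Moreover, $\sup_z\pi(z)=o(1)$ by~\eqref{eq:bulkarm}. Dominated convergence gives $\sum_z\pi(z)^3=o(1)$.

If $z$ is at distance at least $\ell/8$ from $A$, then~\eqref{eq:three} is at most $C\pi(z)^3\mu^{|A|}$. These points contribute $o(\mu^{|A|})$ in total.

If $z$ is at distance $s<\ell/8$ from some $a\in A$, then $\pi(z)\le C\mu$. In the factor containing $a$, we use only arms of length $s/4$ at $a$ and at $z$. Together they cost at most $C/(1+s)$. Thus~\eqref{eq:three} is at most $C\mu^{|A|+1}/(1+s)$. Since $\mu\le C\ell^{-1/2}$, these points also contribute $o(\mu^{|A|})$.

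Combining the three steps, for all $n$ and $\delta$,
\[
\limsup\ \mu^{-|A|}\,\W^{A,\varnothing}(\Bad_x)\le C(\epsilon_n+n\delta),
\]
where $\epsilon_n\to0$ is the tail bound from Step 1. Let $\delta\to0$ and then $n\to\infty$.
\end{proof}

From now on, $x$ and $y$ are marked points on the top side, with $x$ to the left of $y$. All columns have length at least $10\ell$. Let $u,v$ be feet, with $u$ to the left of $v$.

On the event defining $N_v$ in~\eqref{eq:four}, $\eta_1$ joins $x$ to $v$ and $u$ to $y$. These paths meet without being connected in $\omega$. So $N_v=o(\mu^4)$, by Proposition~\ref{prop:planar} with $S=\varnothing$. Consequently,
\begin{equation}\label{eq:pf}
0\le\langle\sigma_x\sigma_y\sigma_u\sigma_v\rangle_D-G_D(x,y)G_D(u,v)=\Delta(u,v)+o(\mu^4).
\end{equation}

\subsection{Estimates near a rough floor}

Let $\kappa\ge1000$ and $\kappa'\ge10\kappa$ be integers, to be fixed in the next lemma. Suppose that $D\subset\{x_2\ge h-\ell\}$, where $h\in\ell\Z$ and $h\le-\kappa'\ell$.

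A cell $\cell\not\subset D$ of the row $\{h-\ell\le x_2\le h\}$ is \emph{available} if $D$ reaches down to height $h$ in every column within distance $\kappa'\ell$ of $\cell$. For such a cell, let $u$ and $v$ be the feet of the columns $\kappa$ steps to its left and right. Let $S$ be the set of points of $D$ within distance $\varrho$ of $\cell$. Let $S_1$ and $S_2$ be the translates of $\Lambda_{12\ell}$ and $\Lambda_{24\ell}$ to the center of $\cell$.

\begin{lemma}\label{lem:floor}
A foot at height $h$ or $h-\ell$ has an arm of length $n\ge200\ell$ with conditional probability at most $CM(n)$. Moreover, $\kappa$ and $\kappa'$ can be chosen, depending only on $J$, so that every available cell satisfies
\[
G_D(u,v)\ge c\mu^2\qquad\text{and}\qquad\phi_D(u\lra v,\ u\lra S_2)\le\tfrac14G_D(u,v).
\]
\end{lemma}

\begin{proof}
In the half-plane $\{x_2\ge h-\ell\}$, consider a box of side $50\ell$ standing on the boundary. Remove it, and wire instead the layer along the new sides. An arch surrounds this layer, so~\eqref{eq:replace} applies. Take for $X$ the outer layer of a concentric half-box of size of order $n$. By~\ref{R:Markov}, the box is connected to distance $n$ with conditional probability at most $CM(n)/\mu$.

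A foot has an arm of length $\ell/4$ with conditional probability at most $C\mu$. Multiplying the two bounds gives the first claim. Using disjoint regions around $u$, $v$ and $S_2$, we also get
\begin{equation}\label{eq:visit}
\phi_D(u\lra v,\ u\lra S_2)\le CM(\kappa\ell)^3/\mu\le C\kappa^{-1/4}G(\kappa\ell),
\end{equation}
where the last step uses~\eqref{eq:reg}.

Next, let $u',v'$ be the points at height $h$ in the middle of the columns $\kappa-1$ steps from $\cell$. Let $X_u,X_v$ be the parts of these two columns below height $h+\ell$. By~\eqref{eq:conf}, \eqref{eq:reg} and doubling, we can take $\kappa'=\kappa'(\kappa)$ so large that
\[
G_{D\cap\{x_2\ge h\}}(u',v')\ge cG(\kappa\ell),
\]
with $c$ independent of $\kappa$. By~\ref{R:Markov}, the left side is at most $C\mu^2G_D(X_u,X_v)$.

Remove $X_u$ and $X_v$, and wire instead the layers along the new sides. These layers are surrounded by arches starting at $u$ and at $v$. Two applications of~\eqref{eq:replace} give $G_D(X_u,X_v)\le C\mu^{-2}G_D(u,v)$. Hence $G_D(u,v)\ge cG(\kappa\ell)$, with $c$ independent of $\kappa$. Compare with~\eqref{eq:visit} and fix $\kappa$ large.
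\end{proof}

\subsection{Adding one cell}

In a planar model, a path from $u$ to $v$ would screen the cell from $x$ and $y$. The next proposition is the form of this statement that survives without planarity.

\begin{proposition}\label{prop:bump}
For every available cell $\cell$,
\[
G_{D\cup\cell}(x,y)-G_D(x,y)\le\frac{2\,\Delta(u,v)}{G_D(u,v)}+o(\mu^2).
\]
\end{proposition}

\begin{proof}
Once $S$ is wired, the cell has no effect. It is therefore enough to bound
\[
\Eff=G_D^S(x,y)-G_D(x,y).
\]
Wire $S$ in $\eta_1$ only. Switching along a path from $x$ to $y$ gives
\[
\Eff=\W^{xy,\varnothing}(x\nlra y),\qquad\W^{xy,uv}(x\lra y)\le\langle\sigma_x\sigma_y\sigma_u\sigma_v\rangle_D .
\]
The total mass of $\W^{xy,uv}$ is $(G_D(x,y)+\Eff)G_D(u,v)$. So~\eqref{eq:pf} yields
\begin{equation}\label{eq:screen}
\Eff\,G_D(u,v)\le\Delta(u,v)+\W^{xy,uv}(x\nlra y)+o(\mu^4).
\end{equation}
If $x\nlra y$, then $u$ is not connected to both $x$ and $y$. We claim that
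\begin{equation}\label{eq:claim}
\W^{xy,uv}(x\nlra y,\ x\nlra u)\le\tfrac14\,\Eff\,G_D(u,v)+o(\mu^4).
\end{equation}
The same bound then holds with $x$ and $y$ exchanged. The proposition follows from~\eqref{eq:screen} and $G_D(u,v)\ge c\mu^2$.

Let $\mathcal C$ be the cluster of $x$ in $\omega$. Fix $\eta_1$, fix a value of $\mathcal C$ not containing $u$, and fix everything on the edges touching $\mathcal C$. The weight under $\W^{xy,uv}$ is then the weight under $\W^{xy,\varnothing}$, times the $\W^{uv}_{D\setminus\mathcal C}$-weight of the rest of $\eta_2$. We use this factorization in each of two cases.

\emph{Case 1: $\eta_2$ joins $u$ to $S_2$.} By~\ref{R:FK}, monotonicity and Lemma~\ref{lem:floor},
\[
\W^{uv}_{D\setminus\mathcal C}(u\lra S_2)\le\phi_D(u\lra v,\ u\lra S_2)\le\tfrac14G_D(u,v).
\]
This case contributes at most $\frac14\Eff\,G_D(u,v)$ to~\eqref{eq:claim}.

\emph{Case 2: $\omega$ contains a path from $u$ to $v$ avoiding $S_2$.} This covers all remaining configurations. Let $P=P(\omega)$ be the first such path in a fixed order, and put $\eta_1'=\eta_1\triangle P$. Since $P$ is disjoint from $\mathcal C$, the component $\K_x$ is the same in $\eta_1$ and $\eta_1'$. Since $x\nlra y$, it contains a path from $x$ to $S$. Stop the shadow of this path at its first point $q$ in $S_1$, and shift it by $(\frac13,\frac13)$. Call the resulting curve $\gamma$. It starts above the top side of $D$.

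For a set of edges $E$, let $i(E)\in\Z/2\Z$ count the crossings between their shadows and $\gamma$. This quantity is additive under symmetric differences. Extend $\gamma$ by an upward ray at its start and a downward ray at its end. The extended curve separates $u$ from $v$ modulo $2$, and the shadow of $P$ avoids both rays. Therefore $i(P)=1$.

The components of $\eta_1$ and of $\eta_1'$ that share no vertex with $P$ are the same. Hence one of these two configurations has a component $\K$ that shares a vertex with $P$ and satisfies $i(\K)=1$. This component is not connected to $x$ in $\omega$. It meets $\K_x$ at distance at least $10\ell$ from $S$, and it has a vertex outside $S_2$. Its diameter is at least $10\ell$, for one of the following reasons.
\begin{itemize}
\item If $\K$ has a vertex of odd degree in $S$, it joins $S$ to the complement of $S_2$.
\item If $\K$ has vertices of odd degree but none in $S$, it contains two of the points $y,u,v$.
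\item If all degrees in $\K$ are even, then $i(\K)=1$ means that its shadow winds around the endpoint of $\gamma$, which is next to $q\in S_1$.
\end{itemize}
Thus $\Bad_x$ occurs for $(\eta_1,\omega)$ or for $(\eta_1',\omega)$.

The event $\Bad_x$ depends only on $\eta_1$ and $\mathcal C$. By the factorization, the first alternative has weight at most $G_D(u,v)\,\W^{xy,\varnothing}(\Bad_x)$. By switching along $P$, the second has weight at most $\W^{xyuv,\varnothing}(\Bad_x)$. Both are $o(\mu^4)$ by Proposition~\ref{prop:planar}. This proves~\eqref{eq:claim}.
\end{proof}

\begin{corollary}\label{cor:sum}
Let $\kappa'\ell\le L\le|h|$. Then
\[
\sum_{\cell\text{ available}}\bigl(G_{D\cup\cell}(x,y)-G_D(x,y)\bigr)\le C\,G(L)^2/\mu^2+o(\mu^2).
\]
\end{corollary}

\begin{proof}
Let $p_j$ be the foot of column $j$. For the feet at height $h$ or $h-\ell$, put
\[
w_j=\mu^{-2}\bigl(G_D(x,p_j),G_D(y,p_j)\bigr).
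\]
By Lemma~\ref{lem:floor}, $w_j\in[0,H]^2$, where $H=CG(L)/\mu^2$ is bounded. By~\eqref{eq:pf}, for $i<j$,
\[
\det(w_i,w_j)=\mu^{-4}\Delta(p_i,p_j)\ge-o(1).
\]
In any subsequential limit, the nonzero vectors $w_j$ are therefore ordered by angle. As $j$ runs through a residue class modulo $2\kappa$, the triangles with vertices $0,w_{j-\kappa},w_{j+\kappa}$ then have disjoint interiors and lie in $[0,H]^2$. Their total area is at most $H^2$. Hence
\[
\sum_j|\Delta(p_{j-\kappa},p_{j+\kappa})|\le\bigl(4\kappa H^2+o(1)\bigr)\mu^4 ,
\]
where the sum is over the columns of available cells. Conclude with Proposition~\ref{prop:bump} and Lemma~\ref{lem:floor}.
\end{proof}

\section{Lower bound on $G$}\label{sec:LB}

It remains to prove Item~\ref{it:low} of Theorem~\ref{thm:main}. Fix $\epsilon\in(0,1)$ and let $\Phi(n)=n^{1+\epsilon}G(n)$. We show that there is $Q_*$ such that every large $r$ admits some $s\in(r,Q_*r]$ with $\Phi(s)>\Phi(r)$. Iterating from $m$ then gives a sequence with bounded ratios along which $\Phi$ increases. By Proposition~\ref{prop:doub}, $\Phi(n)\ge c_\epsilon\Phi(m)$ follows for all $n\ge m$.

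Suppose that there is no such $Q_*$. Then there are sequences $r\to\infty$ and $Q_*\to\infty$ along which
\begin{equation}\label{eq:contra}
G(s)\le(r/s)^{1+\epsilon}G(r)\qquad(r\le s\le Q_*r).
\end{equation}

\subsection{Two regular scales}

Fix a large integer $\Theta$. The constants $c,C$ below do not depend on it. Let $r'$ maximize $\sqrt s\,G(s)$ on $[\Theta r,Q_*r]$. By doubling and~\eqref{eq:contra},
\[
c\,\Theta^{-5/2}\sqrt r\,G(r)\le\sqrt{r'}\,G(r')\le(r/r')^{1/2}\sqrt r\,G(r).
\]
So $r'\le C\Theta^5r$, and both $r$ and $r'$ are eventually regular. Let $\ell$ be the unit of $r$ and $\mu^2=G(r)$. Let $L$ be the unit of $r'$, rounded up to a multiple of $\ell$. Then
\begin{equation}\label{eq:scales}
\Theta\le L/\ell\le C\Theta^5,\qquad c\,(\ell/L)^3\le G(L)/\mu^2\le C(\ell/L)^{1+\epsilon}.
\end{equation}

\subsection{Moving the boundary has a macroscopic effect}

Let $f=f_L$ and $h=h_L$ be the strip functions defined as in Section~\ref{sec:UB}. Lemma~\ref{lem:good}(c) at the scale $r'$ gives $h(0)\ge cG(L)$. Lemma~\ref{lem:cross}(a) gives
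\[
f(t+t')h(0)\le Cf(t)h(t'),\qquad h(t+t')h(0)\le Cf(t)f(t').
\]
Thus $\psi=C\max(f,h)/G(L)$ is submultiplicative for a suitable $C$.

We have $f\le G$ and $h(2t)\le CG(t)^2/G(L)$. So the regularity of $r'$ provides a constant $k_0$ with $\psi(k_0L)\le\frac12$. Therefore $f(jk_0L)\le C2^{-j}G(L)$, whereas $G(jk_0L)\ge cj^{-3}G(L)$. We can then fix a constant $k_1$ such that
\[
f(k_1L)\le\tfrac14G(k_1L).
\]
By~\eqref{eq:conf} and the regularity of $r'$, there is also a constant $k_2>k_1$ such that
\[
G_{B_{k_2L}}(0,(k_1L,0))\ge\tfrac12G(k_1L).
\]

Let $I=k_2L/\ell$, and put $n_i=2k_2L+2(I-i)\kappa'\ell$ for $0\le i\le I$. Define terraces by
\[
D_0=[-n_0,n_0]\times[-L,0],\qquad D_i=D_{i-1}\cup\bigl([-n_i,n_i]\times[-L-i\ell,0]\bigr).
\]
Take $x=(\ell/2,0)$ and $y=x+(k_1L,0)$. The terrace $D_0$ lies in a strip of width $L$, and $D_I$ contains a half-box of size $k_2L$ based at $x$. Hence
\begin{equation}\label{eq:total}
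G_{D_I}(x,y)-G_{D_0}(x,y)\ge\tfrac14G(k_1L)\ge c\,G(L).
\end{equation}

\subsection{Moving it one cell at a time}

To pass from $D_{i-1}$ to $D_i$, we add a row of at most $CL/\ell$ cells. Whatever the order, each missing cell of this row is available. At each step, we add the one that increases the correlation between $x$ and $y$ the least.

All the terraces involved have a number of cells bounded in terms of $\Theta$, so Corollary~\ref{cor:sum} applies uniformly. When $m$ cells of the row are missing, the increase is at most
\[
\frac Cm\,\frac{G(L)^2}{\mu^2}+o(\mu^2).
\]
Sum over $m$ and over the $I$ rows, and compare with~\eqref{eq:total}:
\[
c\,G(L)\le C\,\frac L\ell\,\log\Bigl(\frac L\ell\Bigr)\frac{G(L)^2}{\mu^2}+o(\mu^2).
\]
For fixed $\Theta$, the error term is $o(G(L))$ by~\eqref{eq:scales}. The upper bound in~\eqref{eq:scales} then gives
\[
c\le C\,(\ell/L)^{\epsilon}\log(L/\ell)+o(1).
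\]
Since $L/\ell\ge\Theta$, this is false when $\Theta$ is large. The proof of Theorem~\ref{thm:main} is complete. \qed

\appendix

\section{Two facts about wired annuli}

\begin{lemma}\label{lem:crit}
At $\beta=\betac$, we have $\alpha(L)\ge c$ for all $L\ge10\varrho$.
\end{lemma}

\begin{proof}
This is the usual finite-size criterion. The quantity $\alpha(L)$ is continuous in $\beta$. If it is smaller than $c$ at $\betac$, the same holds at some $\beta>\betac$.

By~\ref{R:Markov}, each annulus $z+(\Lambda_{3L}\setminus\Lambda_L)$, $z\in L\Z^2$, is then crossed with conditional probability at most $2c$. A long open path produces a path of $n$ crossed annuli in this coarse lattice, a fixed fraction of which are well separated. If $c$ is small enough, a union bound over such paths excludes percolation in the wired measure. This contradicts $\beta>\betac$.
\end{proof}

The second fact relies on an inequality of Ding, Song and Sun~\cite{DSS}. Consider a ferromagnetic Ising model on a finite graph. Let $g$ be a field with values in $[-\infty,\infty]$ and $h$ a field with values in $[0,\infty]$, never both infinite at the same vertex. Then, for every vertex $a$,
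\begin{equation}\label{eq:DSS}
\langle\sigma_a\rangle_{g+h}-\langle\sigma_a\rangle_{g-h}\le\langle\sigma_a\rangle_h-\langle\sigma_a\rangle_{-h}.
\end{equation}

\begin{lemma}\label{lem:sub}
Let $L\ge R\ge10\varrho$ and $\St=\St_{2L+2\varrho}$. Then
\[
\artanh\alpha(L)\le C(L/R)^2\sup_{I,I'}\artanh G_\St(I,I'),
\]
where $I,I'$ range over layers along arcs of length $R$ on opposite sides of $\St$. The same holds with single vertices within distance $\varrho$ of the two sides in place of $I,I'$, and with $L^2$ in place of $(L/R)^2$.
\end{lemma}

\begin{proof}
Write $\chi(g)=\artanh\langle\sigma_a\rangle_g$. Adding a field $\lambda$ at $a$ shifts $\chi$ by $\lambda$. Choose $\lambda$ so that the two magnetizations on the left of~\eqref{eq:DSS} are opposite. This gives
\[
\chi(g+h)-\chi(g-h)\le2\chi(h).
\]
Let $X,Y_1,Y_2$ be disjoint, and let $a$ be the wired set $X$. Change the spins from $-$ to $+$ first on $Y_1$ and then on $Y_2$. Applying the last inequality to each change yields
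\begin{equation}\label{eq:subadd}
\artanh G_D(X,Y_1\cup Y_2)\le\artanh G_D(X,Y_1)+\artanh G_D(X,Y_2).
\end{equation}

Take $D=\Lambda_{3L+\varrho}$, so that $\alpha(L)=G_D(\Lambda_L,D\setminus\Lambda_{3L})$. By~\eqref{eq:subadd} and symmetry, we may replace the outer set by $D\cap\{x_2>3L\}$, at the cost of a factor $4$. Enlarge the inner set to $D\cap\{x_2\le L\}$. The part of $D$ below height $L-\varrho$ then plays no role.

We are left with two wired layers on opposite sides of a rectangle of height $2L+2\varrho$. Split each of them into at most $CL/R$ pieces, or into single vertices, and apply~\eqref{eq:subadd} on both sides. Finally, enlarge the rectangle to the strip.
\end{proof}

\end{document}
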